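\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[margin=2.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\cO}{\mathcal O}
\newcommand{\id}{\mathrm{id}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[An $h$-principle for hypersurfaces in $\C^n$]{An $h$-principle for compact strongly pseudoconvex hypersurfaces in $\C^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{32V30, 32Q28, 32Q40, 32M17}
\keywords{Global embeddability of CR manifolds, Stein domains, $h$-principle}

\begin{document}

\begin{abstract}
By gluing polynomially convex pieces along a Lefschetz fibration, we prove that a Stein domain of dimension $n\ge3$ is biholomorphic to a domain in $\C^n$ if and only if it has a smooth embedding into $\C^n$ that induces the correct homotopy class of almost complex structures. This was known only after a deformation of the complex structure. As a consequence, we characterize the compact strongly pseudoconvex CR manifolds of dimension at least five that are hypersurfaces in complex Euclidean space.
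\end{abstract}

\maketitle

\section{Introduction}

This paper determines which compact strongly pseudoconvex CR manifolds of dimension $2n-1\ge5$ can be realized as hypersurfaces in $\C^n$.

The question is nontrivial even for homogeneous manifolds. The classification of Morimoto and Nagano~\cite{MN} raised it for the boundaries $M^n_t$, $t>1$, of the Grauert tubes over the round spheres $S^3$ and $S^7$. Isaev~\cite{Is} excluded $M^7_t$, using the fact that $S^7$ has no totally real embedding into $\C^7$~\cite{Gr,SZ}, and he embedded $M_t^3$ for an explicit range of $t$ near $1$. Recently Fang~\cite{Fa} embedded every $M^3_t$, by explicit maps that exploit the automorphisms of the affine quadric.

In general, a connected hypersurface of this kind bounds a \emph{Stein domain}, that is, a compact regular sublevel set of a strictly plurisubharmonic exhaustion function on a Stein manifold. So one has to decide which Stein domains are domains in $\C^n$. Building on Eliashberg's handle construction~\cite{El} (see also~\cite{FS}), Cieliebak and Eliashberg~\cite{CE} solved this problem up to deformation. We write $i$ for the complex structure of $\C^n$.

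\begin{theorem}[Cieliebak--Eliashberg, 2015]
A smooth embedding $\phi$ of a Stein domain $(W,J)$ of dimension $n\ge3$ into $\C^n$ is isotopic to a deformation equivalence onto a strongly pseudoconvex domain if and only if $\phi^*i$ is homotopic to $J$ through almost complex structures.
\end{theorem}

The deformation replaces $W$ by a thin handlebody and changes the CR structure of its boundary. In particular, the theorem says nothing about a given $M_t^3$. We show that no deformation is needed.

\begin{theorem}\label{thm:main}
Let $(X,J)$ be a Stein manifold of dimension $n\ge3$, and let $\phi$ be a diffeomorphism of $X$ onto an open subset of $\C^n$ such that $\phi^*i$ is homotopic to $J$ through almost complex structures. Then every compact set $K\subset X$ has a neighborhood on which $\phi$ is smoothly isotopic to a holomorphic embedding into $\C^n$.
\end{theorem}

A holomorphic embedding obviously satisfies the hypothesis. Applying Theorem~\ref{thm:main} to a slight enlargement of a Stein domain, we therefore obtain the following characterization.

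\begin{theorem}
A Stein domain $(W,J)$ of dimension $n\ge3$ embeds holomorphically into $\C^n$ if and only if it has a smooth embedding $\phi:W\to\C^n$ with $\phi^*i$ homotopic to $J$. A smooth compact connected strongly pseudoconvex CR manifold of dimension $2n-1\ge5$ is CR-equivalent to a hypersurface in $\C^n$ if and only if it bounds such a Stein domain.
\end{theorem}

\begin{corollary}
Let $n\ge3$.
\begin{enumerate}
\item Embeddability into $\C^n$ is a deformation invariant of $n$-dimensional Stein domains.
\item Every contractible $n$-dimensional Stein domain is a domain in $\C^n$.
\item A compact Grauert tube, of any radius, over a closed $n$-manifold $S$ is a domain in $\C^n$ if and only if $S$ has a totally real embedding into $\C^n$. This holds for every closed orientable $3$-manifold.
\item A three-dimensional Stein domain $W$ without $2$-torsion in $H^2(W;\mathbb Z)$ is a domain in $\C^3$ if and only if $c_1(W)=0$ and $W$ embeds smoothly into $\R^6$.
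\end{enumerate}
\end{corollary}

\begin{proof}
Part (1) is immediate. In (2) the boundary is simply connected, so the domain is diffeomorphic to a ball by the $h$-cobordism theorem. Part (3) follows from (1), the corresponding statement up to deformation in~\cite{CE}, and~\cite{F86}. In (4), choose $\phi$ orientation preserving. It identifies $J$ with a map from $W$ to $SO(6)/U(3)=\mathbb{CP}^3$, up to homotopy. Since $W$ retracts to a $3$-complex, this map is classified by a class $\alpha\in H^2(W;\mathbb Z)$, and $2\alpha=\pm c_1(W)$.
\end{proof}

The embeddability of $M_t^3$ is the case of the round $S^3$ in (3). Our method does not cover $n=2$, and it does not embed the whole open manifold $X$.

Here is the idea of the proof. Anders\'en--Lempert theory moves polynomially convex sets freely, but our domains need not have polynomially convex images at all. We therefore build the image as a union of \emph{two} polynomially convex sets. A Lefschetz fibration of Giroux and Pardon~\cite{GP} cuts the domain into thin slabs, and the two sets are the unions of the even and of the odd slabs. Two facts make this work. First, pieces of complex hypersurfaces are generically polynomially convex, which allows us to embed one fiber after another. Second, when $n\ge3$, a shear can push one of the two sets off the other while nearly fixing their common part.

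The scheme of bumps and gluing is Forstneri\v c's~\cite{F03}. Lemma~\ref{lem:lac} is modeled on the lacunary constructions of pluripolar graphs~\cite{LMP}. The use of large shears is in the spirit of Wold~\cite{Wo}, and the contractions in Section~\ref{sec:hyp} are in the spirit of the Runge tubes of Forstneri\v c and Wold~\cite{FW}.

\section{The basic tools}

Throughout, $X$ is a Stein manifold of dimension $n\ge3$, and \emph{$\cO$-convex} means compact and $\cO(X)$-convex. We abbreviate plurisubharmonic to psh, and write $z=(z_1,z')$ and $z_k=x_k+iy_k$.

An \emph{embedding of} a compact set $Q\subset X$ is an injective holomorphic map from a neighborhood of $Q$ in $X$ to $\C^n$. An embedding $f$ is \emph{Runge on} an $\cO$-convex set $Q$ if $f(Q)$ is polynomially convex. We write $f\sim g$ on $Q$ if $f$ and $g$ are joined by a path of Runge embeddings of $Q$, defined on a common neighborhood. Approximation \emph{near} $Q$ means uniform approximation on a neighborhood that does not depend on the accuracy. We write $df\simeq\theta$ if $df$ is homotopic to $\theta$ through complex trivializations of $TX$ over the set in question.

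We use the following known facts. General references are~\cite{F17,St}.

\smallskip
\noindent\textbf{(T1)} Let $f$ be injective and holomorphic on an open set $U$ containing an $\cO$-convex set $Q$. If the polynomial hull of $f(Q)$ lies in $f(U)$, then $f$ is Runge on $Q$, by the Oka--Weil theorem. Hulls are upper semicontinuous. Hence a Runge embedding of $Q$, and every map close to it near $Q$, is Runge on all $\cO$-convex subsets of a fixed neighborhood of $Q$. Likewise, holomorphic maps close to the identity near $Q$ preserve its $\cO$-convexity.

\smallskip
\noindent\textbf{(T2)} If $L,M$ are compact subsets of an open polydisc and $M$ lies in a closed analytic subset $Z$ of that polydisc, then $\widehat{L\cup M}\subset\widehat L\cup Z$. If $Y\subset X$ is closed and analytic, and $P,H$ are $\cO$-convex with $P\cap Y\subset H\subset Y$, then $P\cup H$ is $\cO$-convex. The union of a polynomially convex set and a disjoint smooth arc is polynomially convex.

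\smallskip
\noindent\textbf{(T3)} The complement of a polynomially convex set in $\C^k$, $k\ge2$, is $(k-1)$-connected~\cite{F94}.

\smallskip
\noindent\textbf{(T4)} Let $\varphi_s$ be a path of injective holomorphic maps near a compact set $L\subset\C^n$, with $\varphi_0=\id$ and all $\varphi_s(L)$ polynomially convex. Then $\varphi_1$ can be approximated near $L$ by automorphisms of $\C^n$~\cite{AL,FR}. These can be chosen to preserve $z_1$ if the $\varphi_s$ do~\cite{Ku}. They can be chosen to depend continuously on a further parameter $t\in[0,1]$ of the data, and to be the identity for $t=0,1$ if the isotopy is trivial there (see~\cite[\S4]{DFW}).

\smallskip
\noindent\textbf{(T5)} Let $(A,B)$ be a Cartan pair: $A,B,A\cap B,A\cup B$ are Stein compacta and $\overline{A\setminus B}\cap\overline{B\setminus A}=\emptyset$. Let $f$ be an embedding of $A$, and let $g$ be an embedding of a fixed neighborhood of $B$ that is sufficiently close to $f$ near $A\cap B$. Then $f\circ\alpha=g\circ\beta$ near $A\cap B$, where $\alpha,\beta$ are holomorphic, close to the identity near $A$ and $B$ respectively, and depend continuously on the data (\cite[Theorem 4.1]{F03}; see also~\cite[\S4]{DeFW}). The glued map is locally biholomorphic. It is an embedding of $A\cup B$ if $f$ and $g$ map fixed neighborhoods of $\overline{A\setminus B}$ and $\overline{B\setminus A}$, respectively, to disjoint sets.

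\smallskip
\noindent\textbf{(T6)} Let $P$ and $P\cup M$ be $\cO$-convex, with $M$ a compact totally real manifold. A smooth map that is holomorphic near $P$ and has complex linear differential along $M$ can be approximated by holomorphic maps, near $P$ and to first order along $M$, also in families. The $\cO$-convexity of $P\cup M$ is stable under perturbations that are small and holomorphic near $P$ and $C^1$-small on $M$~\cite{LW}.

\smallskip
\noindent\textbf{(T7)} Totally real immersions into $\C^n$ satisfy the relative, parametric, $C^0$-dense $h$-principle. Moreover, suppose that the differential of a smooth embedding is joined to a totally real monomorphism by a path of monomorphisms. Then this path can be deformed, with its end staying totally real, to the differential of a $C^0$-small isotopy. This also holds relative to a closed set near which the path is constant~\cite{Gr,EM}.

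\section{The convexity of generic hypersurfaces}

\begin{lemma}\label{lem:lac}
Let $Q$ be $\cO$-convex, and let $f_t=(\pi_t,w_t):X\to\C^{n-1}\times\C$, $t\in[0,1]$, be a path of holomorphic maps. Let $L_t$ be polynomially convex, and let $\Delta$ be an open disc with $L_t\cup f_t(Q)\subset\Delta^n$. Let $Y_t$ be analytic subsets of open subsets of $X$, and put $Z_t=Y_t\cap\pi_t^{-1}(\overline\Delta{}^{n-1})$. Suppose that the families $L_t$ and $Z_t$ have compact graphs, and that $O_t\supset L_t\cup f_t(Q\cap Y_t)$ is a family with open graph. Then there is $q\in\cO(X)$, arbitrarily small near $Q$, such that the hull of
\[
L_t\cup(\pi_t,w_t+q)(Q\cap Y_t)
\]
lies in $O_t$ for every $t$.
\end{lemma}

\begin{proof}
Let $\varrho\ge0$ be a smooth psh exhaustion function with zero set $Q$. Choose $r_0,\varepsilon>0$ such that $O_t$ contains the $\varepsilon$-neighborhood of $f_t(Z_t\cap\{\varrho\le2r_0\})$ for all $t$.

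For $(t,a)\in[0,1]\times\overline\Delta{}^{n-1}$, the fiber $Z_t\cap\pi_t^{-1}(a)$ is compact and analytic, hence finite. Choose $r\in(r_0,2r_0)$ that is not a value of $\varrho$ on this fiber. Choose $g\in\cO(X)$ with $|g|<1$ on $\{\varrho\le r\}$ and $|g|>1$ at the remaining points of the fiber. Every point of a nearby fiber then satisfies $\varrho<r$ or $|g|>1$. We obtain a finite cover of $[0,1]\times\overline\Delta{}^{n-1}$ by compact sets $E_k$ with such data $r_k,g_k$. We number them so that $r_1\ge r_2\ge\cdots$.

Put $q_k=g_1^{N_1}+\dots+g_k^{N_k}$, with the exponents chosen successively. If they are large, then $|q_k|<\varepsilon$ on $\{\varrho\le r_k\}$, because of the ordering. Also $w_t+q_k\notin\Delta$ at those points of the fibers over $E_k$ where $\varrho\ge r_k$. By Remmert's theorem and (T2), the hull corresponding to $q_k$ lies in
\[
L_t\cup\big(\Delta^n\cap(\pi_t,w_t+q_k)(Z_t)\big).
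\]
Its part over $E_k$ therefore lies in $O_t$. By semicontinuity of hulls, this persists if the later terms are small enough on $Q$. The last $q_k$ is the required function.
\end{proof}

\begin{lemma}\label{lem:gen}
Let $P\subset Q$ be $\cO$-convex, and let $Y\subset X$ be a closed complex hypersurface. Every embedding of $Q$ that is Runge on $P$ can be approximated near $Q$ by embeddings that are Runge on $P\cup(Q\cap Y)$. The same holds for paths of embeddings, and end points that already have this property can be kept.
\end{lemma}

\begin{proof}
Let the path $f_t$ be defined on $U$. Put $O_t=f_t(U)$ and $L_t=f_t(P')$, where $P'$ is a small $\cO$-convex neighborhood of $P$. Approximate $f_t$ on an $\cO$-convex neighborhood $Q'\subset U$ of $Q$ by maps $(\pi_t,w_t)$ holomorphic on $X$.

By Bishop's theorem~\cite{Bi}, there is a holomorphic map $\ell:X\to\C^{n-1}$ that is almost proper on $Y$: preimages in $Y$ of compact sets have compact components. Scale it so that $\max|\ell_k|<1$ on $Q'$. Let $\Pi\Subset Y$ be the union of the components of $Y\cap\{\max|\ell_k|<2\}$ that meet $Q'$. Adding $(\ell_1^N,\dots,\ell_{n-1}^N)$ to $\pi_t$ changes it little on $Q'$ and makes it arbitrarily large on $\partial\Pi$. Now apply Lemma~\ref{lem:lac} with $Y_t=\Pi$, and then (T1). The end points are restored by linear interpolation.
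\end{proof}

The next lemma splits a totally real handle of top dimension into two Runge pieces.

\begin{lemma}\label{lem:disc}
Let $D\subset X$ be a finite disjoint union of closed real-analytic totally real $n$-discs, and let $D'$ be the union of smaller concentric discs. Suppose that $P\cap D=\partial D$ and that $P$, $P\cup D$, $D'$ and $P\cup\overline{D\setminus D'}$ are $\cO$-convex. Let $f$ be an embedding of $P\cup D$ that is Runge on $P$. Then $f$ can be approximated near $P$ by embeddings $f'$ of $P\cup D$ that are Runge on $D'$ and on $P\cup\overline{D\setminus D'}$. They are smoothly isotopic to $f$ and satisfy $df'\simeq df$.
\end{lemma}

\begin{proof}
Let $O$ be the image of the domain of $f$. Identify $D$ with a union of balls in $\R^n$, and approximate $f$ near $D$ by a polynomial map $p:\C^n\to\C^n$. Call $M\subset D$ a \emph{wall} if it is the set where one real coordinate of $u\in D$, or one real coordinate of $p(u)$, takes finitely many prescribed values. We claim:
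\begin{quote}
$(*)$ If $L\subset O$ is polynomially convex and $M$ is a wall, then after a small perturbation of $p$ the set $L\cup p(M)$ lies in the interior of a polynomially convex subset of $O$.
\end{quote}
Let $\lambda$ be the polynomial on $\C^n$ that extends the coordinate defining $M$. Let $w$ be a component of $p$ not involved in $\lambda$, and let $\pi$ consist of the other components. For generic $p$ of a given degree, the leading forms of $(\lambda,\pi)$ have no common zero except the origin. Hence $\pi$ is proper on the level sets of $\lambda$, and Lemma~\ref{lem:lac} in $\C^n$, with $Q=D$, proves $(*)$. The conclusion of $(*)$ is open in $p$, so it can be applied to finitely many walls in turn.

Start with a polynomially convex neighborhood $L_0\subset O$ of $f(P)$, and a closed collar $C$ of $\partial D$ with $f(C)\subset\operatorname{int}L_0$. Take a grid $\mathcal G$ of real coordinate hyperplanes in $\C^n$, so fine that all its cubes near $f(D)$ lie in $O$. By $(*)$, we may assume that $L_0\cup(p(D)\cap\mathcal G)$ lies in the interior of a polynomially convex set $L_1\subset O$. Subdivide $\R^n$ into cubes so small that, for each cube meeting $C\cup(D\cap p^{-1}(\mathcal G))$, its part in $D$ is mapped into $\operatorname{int}L_1$. By $(*)$, enlarge $L_1$ to a polynomially convex set $L_2\subset O$ whose interior also contains the images of the walls of this subdivision.

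The points of $D$ not mapped into $\operatorname{int}L_2$ now lie in finitely many disjoint smooth closed $n$-discs in $D\setminus C$ whose images miss $\mathcal G$. The hull of the union of these images lies in $O$. Indeed, any finite union of slightly shrunken cubes of $\mathcal G$ is polynomially convex, being a union of components of a product of polynomially convex plane sets. We may assume that each component of $D$ contains one of these discs. Within each component, join the discs in the pattern of a tree by disjoint arcs in $D\setminus C$, made of segments parallel to the axes. The arcs lie in walls. By $(*)$, the image of the discs and arcs lies in the interior of a polynomially convex set $L_3\subset O$.

A thin regular neighborhood $D''$ of the discs and arcs consists of one smooth disc in each component of $D$, and
\[
p(D'')\subset\operatorname{int}L_3,\qquad p(\overline{D\setminus D''})\subset\operatorname{int}L_2 .
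\]
Patch $p$ with $f$ inside $C$. Precompose with a diffeomorphism of $D$ that takes $D'$ to $D''$ and is isotopic to the identity relative to a neighborhood of $\partial D$. Finally approximate by (T6). The resulting map has the required properties by (T6) and (T1).
\end{proof}

\section{The gluing of two Runge embeddings}

Let $Z\subset B$ be $\cO$-convex. We call $B$ a \emph{noncritical extension} of $Z$ if, for every neighborhood $U$ of $Z$, there is a smooth psh function $\tau$ near $B$ with the following properties.
\begin{itemize}
\item We have $\tau<0$ on $Z$ and $B\cap\{\tau\le0\}\subset U$.
\item The set $B$ has arbitrarily small compact neighborhoods $\{u_1\le0,\,u_2\le0\}$, with $u_k$ smooth and psh on $X$ and negative on $B$, that satisfy this transversality condition: at each of their points where $\tau\ge0$, some tangent vector $\xi$ has $\xi\tau>0$, and $\xi u_k>0$ for each $u_k$ that vanishes there.
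\end{itemize}

\begin{proposition}\label{prop:glue}
Let $A$, $B$ and $A\cup B$ be $\cO$-convex, and let $B$ be a noncritical extension of a set $Z\supset A\cap B$. Let $f$ be an embedding of $A\cup Z$ that is Runge on $A$. Let $g$ be a Runge embedding of $B$ with $f\sim g$ on $Z$. Then $f$ can be approximated near $A\cup Z$ by embeddings of $A\cup B$ that are Runge on $A$ and on $B$.
\end{proposition}

The proof rests on the following lemma, which needs three coordinates.

\begin{lemma}\label{lem:push}
Let $E\subset\C^n$ be a compact set whose section $F=E\cap\{x_1=0\}$ is nonempty and convex. Let $L$ be a polynomially convex set disjoint from $F$. Then there are automorphisms $\Phi$ of $\C^n$, arbitrarily close to the identity on $E\cap\{x_1\le0\}$, with $\Phi(E\cap\{x_1\ge0\})\cap L=\emptyset$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:push}]
Let $S$ be the segment $z_1(F)$, and let $F_c,L_c$ denote the sections by $\{z_1=c\}$.

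Apply Lemma~\ref{lem:lac} to the identity map, with $\pi=z'$, with $Y_c=\{z_1=c\}$ for $c\in S$, and with $Q$ the convex hull of $E\cap\{x_1\le0\}$. Note that $Q\cap Y_c=F_c$. Take for $O$ the union of disjoint neighborhoods of $L$ and $F$. By (T4), we get an automorphism $\Theta$, close to the identity near $Q$, such that the hull of each $L\cup\Theta(F_c)$ lies in $O$. This hull splits into two disjoint compact parts, which by the Oka--Weil theorem are $L$ and $\Theta(F_c)$. Replacing $L$ by $\Theta^{-1}(L)$, we may thus assume that every $L_c\cup F_c$ is polynomially convex.

Let $R>\max_L|z_2|$, and choose an affine section $b(c)\in F_c$ over $S$. By (T3), each $\C^{n-1}\setminus L_c$ is connected and simply connected. A path or homotopy that avoids $L_c$ also avoids the nearby sections. Hence $b(c)$ can be joined to a fixed point with $|z_2|>R$ by a path in $\C^{n-1}\setminus L_c$ that depends continuously on $c\in S$. After approximation, it depends polynomially on $c$. Shrink $F_c$ towards $b(c)$ and move it along this path, keeping $L_c$ fixed. The sets $L_c\cup F_c$ stay polynomially convex, and so does their union over the segment $S$. By (T4), there is an automorphism $\Psi$ preserving $z_1$ with
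\[
|\Psi_2|>R\ \text{ on }F,\qquad |\Psi_2|<R\ \text{ on }L\cap\{z_1\in S\}.
\]
By compactness, the projections of $\Psi(L)$ and $\Psi(E\cap\{0\le x_1\le2\delta\})$ to the $(z_1,z_2)$-plane are disjoint for some $\delta>0$. Put
\[
\Phi=\Psi^{-1}\circ\Sigma\circ\Psi,\qquad \Sigma(z)=\big(z_1,z_2,z_3+e^{N(z_1-\delta)},z_4,\dots,z_n\big).
\]
As $N\to\infty$, the map $\Phi$ tends to the identity on $E\cap\{x_1\le0\}$. Points of $E$ with $0\le x_1\le2\delta$ are never mapped into $L$, since $\Sigma$ preserves $(z_1,z_2)$. For points with $x_1\ge2\delta$, the translation in $\Sigma$ tends uniformly to infinity.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:glue}]
Use $g$ to identify a neighborhood of $B$ with an open set in $\C^n$. By (T4), $f$ is a uniform limit of automorphisms on a neighborhood $U$ of $Z$. Choose $\tau$ for this $U$, and then $u_1,u_2$ defining a small neighborhood of $B$. For $t\ge t_0>0$ put
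\[
B_t=\{\operatorname{rmax}(u_1,u_2,\tau-t)+\varepsilon|z|^2\le\varepsilon'\}.
\]
Here $t_0$ is small, $\operatorname{rmax}$ is a sufficiently sharp regularized maximum, $\varepsilon>0$ is much smaller than $t_0$, and $\varepsilon'$ is small and generic. By the transversality condition, the $B_t$ form a smooth increasing family of strongly pseudoconvex, polynomially convex compact domains. Their boundaries move only in a compact subset of $\{\tau>0\}$. Moreover
\[
B\cap\{\tau\le0\}\subset\operatorname{int}B_{t_0},\qquad B_{t_0}\subset U,\qquad B\subset\operatorname{int}B_{t_1}
\]
for some $t_1$. Let $A'$ be a small $\cO$-convex neighborhood of $A$, disjoint from $B_{t_0}\cap\{\tau\ge0\}$, and put $L=f(A')$.

By~\cite[Theorem 1.1]{DeFW}, for every $p\in\partial B_t$ some automorphism maps $B_t$ into a closed ball, with only $p$ going to its boundary. So in suitable global coordinates $B_t\cap\{x_1\ge0\}$ is an arbitrarily small convex cap, and $x_1(p)>0$. It remains a small convex cap under $C^2$-small changes of $B_t$. Using compactness in $t$ and partitions of unity, we find compact sets
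\[
B_{t_0}=E_0\subset E_1\subset\dots\subset E_m=B_{t_1}
\]
with the following property. In global coordinates depending on $k$, the set $E_{k+1}\cap\{x_1\ge0\}$ is a convex cap in $\{\tau>0\}$, and $E_{k+1}\cap\{x_1\le0\}\subset E_k$.

We construct automorphisms $\Phi_k$, close to $f$ near $B\cap\{\tau\le0\}$, such that
\[
\Phi_k(E_k\cap\{\tau\ge0\})\cap L=\emptyset .
\]
For $\Phi_0$ take any automorphism close to $f$ on $U$. Given $\Phi_k$, apply Lemma~\ref{lem:push} to $E_{k+1}$ and $\Phi_k^{-1}(L)$, and put $\Phi_{k+1}=\Phi_k\circ\Phi$.

Finally, glue $f$ and $\Phi_m$ by (T5) on the Cartan pair $(A\cup(B\cap\{\tau\le0\}),B)$. The result is an embedding, and it is Runge on $A$ and on $B$ by (T1).
\end{proof}

\section{The extension along hypersurfaces}\label{sec:hyp}

In this section $Y\subset X$ is a closed complex hypersurface.

\begin{proposition}\label{prop:hyp}
Let $H\subset Y$ be $\cO$-convex. Let $P$ be an $\cO$-convex finite disjoint union of sets that are convex in local coordinates. Suppose that $P\cap Y\subset H$ and that $P$ contains the singular points of $Y$. Let $\theta$ be a complex trivialization of $TX$. Then $P\cup H$ has a Runge embedding $g$ with $dg\simeq\theta$. Any two such embeddings $g_0,g_1$ satisfy $g_0\sim g_1$ on $P\cup H$.
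\end{proposition}

We first treat the case in which the topology does not change.

\begin{lemma}\label{lem:bump}
Let $P_1$, $P_2$ and $P=P_1\cup P_2$ be $\cO$-convex. Let $\varrho$ be a smooth strictly psh function on $Y$ without critical values in $[a,b]$, such that the sets $H_s=\{\varrho\le s\}$ are compact for $s$ up to a little beyond $b$. Suppose that $H_a$ contains $P\cap Y$ and the singular points of $Y$.
\begin{enumerate}
\item[(a)] An embedding of $P\cup H_a$ that is Runge on both sets $P_k\cup H_a$ can be approximated near $P\cup H_a$ by embeddings of $P\cup H_b$ that are Runge on both sets $P_k\cup H_b$.
\item[(b)] Let $g_0,g_1$ be Runge embeddings of $P\cup H_b$. A path of Runge embeddings of $P\cup H_a$ joining them can be approximated by paths of Runge embeddings of $P\cup H_b$ joining them.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:bump}]
Start from a level slightly above $a$. By the usual decomposition into convex bumps~\cite{F03}, it suffices to attach one small strongly convex cap. Thus we have an $\cO$-convex set $H'\subset Y$ and a small convex Runge chart $W$, disjoint from $P$, in which $Y=\{z_n=0\}$. After rescaling $z_1$, the cap is
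\[
B=H'\cap W\cap\{x_1\ge-3\},
\]
and it is as small as we wish compared with $W$. Let $Q^s$ and $Q_k^s$ be the sets $P\cup H'$ and $P_k\cup H'$ with $B\cap\{x_1>s\}$ removed. We must pass from $Q=Q^0$ to $P\cup H'$. Put
\[
C=B\cap\{-1\le x_1\le0\},\qquad F=B\cap\{x_1=0\},\qquad B^+=B\cap\{x_1\ge0\}.
\]
Subharmonic functions of $z_1$ that vanish for $x_1\le-2$ extend by zero to psh functions near $P\cup H'$. They show that $Q^s$ and $Q^s_k$ for $s\ge-2$, as well as $Q_1^{-2}\cup C$ and $Q^{-1}\cup F$, are $\cO$-convex. By Lemma~\ref{lem:gen}, it is enough to construct \emph{embeddings} of $P\cup H'$; the Runge property is then restored by a perturbation.

\smallskip
(a) Let $f$ be the given embedding. Let $L_1,L_2$ be the images of small $\cO$-convex neighborhoods of $Q_1^{-2}$ and $Q_2^{-1}$. The sets $L_2$ and $L_1\cup f(C)$ are polynomially convex. Translate the latter so that $L_1\subset\{x_1<-3\}$. Then shrink $f(C)$ within itself, move it around $L_1$, and expand it to $C$. By (T4), we obtain an automorphism $\Psi$ such that $\Psi(L_1)\subset\{x_1<-3\}$ and $\Psi\circ f$ is close to the identity near $C$.

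Fix a small $\eta>0$. Let $E$ be the union of the closed $\eta$-neighborhood of $C\cup B^+$ and a small compact neighborhood of $\Psi(L_1)$. Apply Lemma~\ref{lem:push} to $E$ and $\Psi(L_2)$, with the cutting hyperplane $\{x_1=\eta\}$. The resulting $\Phi$ is close to the identity near $C$, and $\Phi(E\cap\{x_1\ge-\eta\})$ misses $\Psi(L_2)$. It also misses $\Psi(L_1)$, because $\Phi$ is injective and close to the identity near that set. Since $Q^{-1}\subset Q_1^{-2}\cup Q_2^{-1}$, (T5) glues $f$ and $\Psi^{-1}\circ\Phi$ on the pair $(Q,C\cup B^+)$ to an embedding.

\smallskip
(b) Let $f_t$ be the path, with $f_t=g_0$ for $t\le\frac13$ and $f_t=g_1$ for $t\ge\frac23$. We may assume that $g_0,g_1$ are Runge embeddings of an $\cO$-convex set containing $P\cup H'\cup W$.

Make an affine change of coordinates, preserving $z_1$, so that the $z_1$-axis passes through the two points of $F$ where $y_1$ is extremal. Put $\sigma=z_1(B^+)\times\{0\}$. The faces of small strongly convex caps have bounded eccentricity, so $\sigma$ is small when $B$ is. Hence $\sigma$ lies in a slight $\cO$-convex enlargement of $P\cup H'$ whose part in $W\cap\{x_1\ge-3\}$ is still compact. Near this enlargement we have the functions of $z_1$ used above, and the psh functions $\max(0,\log|z'|+Nx_1-\mathrm{const})$. Together with Rossi's local maximum principle, they show that $Q\cup\sigma$ is $\cO$-convex.

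In both steps below, $\lambda:[0,1]\to(0,1]$ is continuous, equals $1$ at the ends, and is sufficiently small on $[\frac13,\frac23]$.

\emph{Step 1: extension to $Q\cup\sigma$.} For small $\varepsilon>0$, the $f_t$ are embeddings of $Q\cup(\sigma\cap\{x_1\le2\varepsilon\})$. Put $\beta=\sigma\cap\{x_1=\varepsilon\}$ and $\sigma^+=\sigma\cap\{x_1\ge\varepsilon\}$. Let $\kappa_\lambda$ be the homothety of ratio $\lambda$ about a point of the segment $\beta$. Then $f_t\circ\kappa_{\lambda(t)}$ is defined near $\sigma^+$ and maps it off $f_t(Q)$.

By (T2) and (T4), there are automorphisms $\Psi_t$, with $\Psi_0=\Psi_1=\id$, that are close to the identity near $f_t(Q)$ and close to $f_t\circ\kappa_{\lambda(t)}\circ f_t^{-1}$ near $f_t(\beta)$. The maps $\Psi_t^{-1}\circ f_t\circ\kappa_{\lambda(t)}$ are close to $f_t$ near $\beta$, and they send a fixed neighborhood of $\sigma^+$ off a fixed neighborhood of $f_t(Q)$. Glue them to $f_t$ by (T5), over a thin strip of $\sigma$ along $\beta$.

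We obtain locally biholomorphic maps $\tilde f_t$ whose double points on $Q\cup\sigma$ all lie in $\sigma\times\sigma$, and this remains so under small perturbations. Let $\varphi\in\cO(X)$ be injective on $\sigma$. The vectors
\[
-\frac{\tilde f_t(p)-\tilde f_t(p')}{\varphi(p)-\varphi(p')},\qquad p\ne p'\in\sigma,\quad t\in[0,1],
\]
depend on five real parameters, so they form a null set in $\C^n$ once the path is made smooth in $t$. For a small vector $v$ outside this set, the maps $\tilde f_t+v\varphi$ are embeddings of $Q\cup\sigma$. Their end points are close to $g_0,g_1$, and can be joined to them linearly. By Lemma~\ref{lem:gen} and a reparametrization, we may now assume that the $f_t$ are Runge embeddings of $Q\cup\sigma$.

\emph{Step 2: extension to $B^+$.} Let $S_t=C\cup\sigma$ for $\frac13<t<\frac23$, and let $S_t$ be the convex hull of $B\cup\sigma$ otherwise. These sets are polynomially convex and star-shaped about a point of $F\cap\sigma$, which we take as the origin. Apply (T4) to the isotopies $f_t(0)+(f_t(sz)-f_t(0))/s$. We get automorphisms $\Theta_t$ with $\Theta_t\circ f_t$ close to the identity near $S_t$.

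Let $L_t$ be the image under $\Theta_t\circ f_t$ of a small $\cO$-convex neighborhood of $Q^{-1}$. It misses a fixed neighborhood of $S_t\cap\{x_1\ge0\}$, and its union with a fixed closed $\eta$-neighborhood $F'$ of $F$ is polynomially convex.

Now let $\kappa_\lambda(z)=(z_1,\lambda z')$. By the choice of the axis, $\kappa_\lambda(F')\subset F'$. Also $\kappa_{\lambda(t)}$ maps a fixed neighborhood of $B^+$ off $L_t$. By (T4), there are automorphisms $\Psi_t$ preserving $z_1$, with $\Psi_0=\Psi_1=\id$, that are close to the identity near $L_t$ and close to $\kappa_{\lambda(t)}$ on $F'$. Put
\[
G_t=\Psi_t^{-1}\circ\kappa_{\lambda(t)}.
\]
Then $G_t$ is close to the identity near $F$ and maps a fixed neighborhood of $B^+$ off $L_t$. Fix a small $\varepsilon>0$. Since $G_t$ preserves $z_1$, it also keeps $B\cap\{x_1\ge\varepsilon\}$ away from $\Theta_t(f_t(C))$. As $Q=Q^{-1}\cup C$, (T5) glues $f_t$ and $\Theta_t^{-1}\circ G_t$ on the pair $(Q^\varepsilon,B^+)$ to a path of embeddings. Its end points are close to $g_0,g_1$ near $P\cup H'$, and we join them linearly.
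\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:hyp}]
We prove the second assertion. The first follows by the same argument without the parameter, using Lemma~\ref{lem:bump}(a).

Let $\theta_t$ be a homotopy from $dg_0$ to $dg_1$. We construct paths $f_t$ of Runge embeddings from $g_0$ to $g_1$ on growing $\cO$-convex sets $Q$, so that $df_t$ is homotopic to $\theta_t$ with fixed ends. For $Q=P$, shrink the components almost to points, linearize, and move them along disjoint paths with the linear parts prescribed by $\theta_t$.

Take a small Runge neighborhood of $H$ in $Y$. Choose on it a strictly psh exhaustion function $\varrho$ such that $\{\varrho\le0\}$ is a small neighborhood of $P\cap Y$ and $\varrho$ is Morse on $\{\varrho\ge0\}$. By~\cite[\S6]{F03}, a sublevel set containing $H$ is reached by finitely many steps of two kinds. Steps of the first kind are as in Lemma~\ref{lem:bump}(b). They preserve the condition on $df_t$, since the smaller set is a deformation retract of the larger.

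In a step of the second kind, a totally real disc $E\subset Y$ of dimension $k\le n-1$ is attached to $Q$ along $\partial E$, and $Q\cup E$ is $\cO$-convex. By isotopy extension, the complements of the sets $f_t(Q)$ form a trivial bundle over $[0,1]$. Its fiber is $k$-connected by (T3). Hence $f_t$ extends continuously over $E$, with the given end points, so that $f_t(E\setminus Q)$ misses $f_t(Q)$. By (T7), we may take these extensions to be totally real immersions in the formal class of $\theta_t$. Since $2k+1<2n$, they are injective after a generic perturbation. Complete their differentials along $E$ to complex isomorphisms in the class of $\theta_t$, by homotopy lifting. Then (T6) gives a path of embeddings of $Q\cup E$, whose end points we restore linearly. Lemma~\ref{lem:gen} makes the path Runge.
\end{proof}

\section{The Lefschetz fibration}

Let $X,\phi,K$ be as in Theorem~\ref{thm:main}. By hypothesis, $d\phi$ is homotopic through real trivializations of $TX$ to a complex trivialization $\theta$.

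Choose a smooth strictly psh exhaustion function $\rho$ with $K\subset\{\rho<0\}$ and with $0$ a regular value. Giroux and Pardon~\cite{GP} proved that there is $\eta>0$ such that, for every large $k$, some function $h$ holomorphic near $\{\rho\le0\}$ satisfies
\[
|h|\le e^{k\rho/2}\ \text{ on }\{\rho\le0\},\qquad |h|+k^{-1/2}\big|dh|_{T^c}\big|>\eta\ \text{ on }\{\rho=0\},
\]
where $T^c$ is the complex tangent bundle of $\{\rho=0\}$. For large $k$, the set $h(K)$ lies in the disc of radius $\eta$, and all fibers over that disc are transverse to $\{\rho=0\}$.

Compose $h$ with a conformal map of the disc onto a square, perturb it, shrink $X$, and rescale $\rho$. We obtain $h\in\cO(X)$ and a closed square $R$, with sides parallel to the axes, such that the following holds over a neighborhood of $R$.
\begin{itemize}
\item For compact $\Omega$ and $r<4$, the set $X_r(\Omega)=\{\rho\le r\}\cap h^{-1}(\Omega)$ is compact, and $K\subset X_0(R)$.
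\item The fibers of $h$ are smooth and transverse to $\{\rho=r\}$ along that set, for $0\le r<4$.
\item The function $h$ has finitely many critical points, all nondegenerate. Their values $c_j$ lie inside $R$ and have distinct imaginary parts.
\end{itemize}
If $\Omega$ is polynomially convex, then $X_r(\Omega)$ is $\cO$-convex. A \emph{forest} is a finite disjoint union of points and compact piecewise smooth trees in $R$. Continuous functions on a forest are uniform limits of polynomials. So a compact subset of $X$ lying over a forest is $\cO$-convex if its fibers are.

\begin{lemma}\label{lem:slide}
Let $r\in\{0,1,2\}$, and let $\Gamma\subset R$ be a smooth compact arc of regular values. There is $\delta>0$, which also serves for all subarcs of $\Gamma$, with the following property. Let $T\supset\Gamma$ be a forest. Let $\psi:T\to T$ be the identity near $\overline{T\setminus\Gamma}$, and on $\Gamma$ an orientation preserving smooth embedding into $\Gamma$ that moves points by less than $\delta$. Then there is an injective holomorphic map $\iota$ from a neighborhood of $X_r(T)$ to $\{\rho<r+1\}$ such that:
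\begin{itemize}
\item $h\circ\iota$ is arbitrarily close to $\psi\circ h$, and $\iota$ is arbitrarily close to the identity over $\overline{T\setminus\Gamma}$;
\item $\iota(X_r(T'))$ is $\cO$-convex for every compact $T'\subset T$.
\end{itemize}
An isotopy from the identity to $\psi$ through such maps lifts in the same way to a path from the identity to $\iota$.
\end{lemma}

\begin{proof}
Let $q(c)=\prod(c-c_j)$. Locally, $q\circ h$ lies in the ideal generated by the partial derivatives of $h$. By Cartan's Theorem B, there is a holomorphic vector field $V$ with $Vh=q\circ h$. Its flow $\varphi_s$ covers the flow $\chi_s$ of $q\,\partial/\partial c$.

Write $\psi(c)=\chi_{u(c)}(c)$, where $u=O(\delta)$ and $u$ vanishes near $\overline{T\setminus\Gamma}$. Approximate $u$ to first order by a holomorphic function $\tilde u$. Then $\tilde\psi(c)=\chi_{\tilde u(c)}(c)$ is injective near $T$. The map
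\[
\iota(x)=\varphi_{\tilde u(h(x))}(x)
\]
covers $\tilde\psi$ and is injective on fibers. For small $\delta$, its inverse is holomorphic near the $\cO$-convex set $X_{r+1}(\tilde\psi(T'))$. Inside this set, $\iota(X_r(T'))$ is the sublevel set $\{\rho\circ\iota^{-1}\le r\}$ of a psh function, so it is $\cO$-convex. The construction works in families.
\end{proof}

\begin{lemma}\label{lem:arc}
Let $T_1$, $T_2$ and $T=T_1\cup T_2$ be forests, and let $r\in\{0,1,2\}$. Let $\gamma\subset R$ be a smooth arc that meets $T$ only at its initial point $c\in T_1\cap T_2$, and contains no critical value except possibly $c$.
\begin{enumerate}
\item[(a)] An embedding of $X_r(T)$ that is Runge on both $X_r(T_k)$ can be approximated by embeddings of $X_r(T\cup\gamma)$ that are Runge on both $X_r(T_k\cup\gamma)$.
\item[(b)] If $g_0,g_1$ are Runge embeddings of $X_{r+1}(T\cup\gamma)$ and $g_0\sim g_1$ on $X_r(T)$, then $g_0\sim g_1$ on $X_r(T\cup\gamma)$.
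\end{enumerate}
\end{lemma}

\begin{proof}
By (T1), both statements hold for a sufficiently short initial piece of $\gamma$. Subdividing the rest, we may assume that $\gamma$ consists of regular values and is shorter than the number $\delta$ of Lemma~\ref{lem:slide}. This number does not depend on the embeddings.

(a) By Lemma~\ref{lem:bump}(a), we may assume that the given map $f$ embeds $X_r(T)\cup X_{r+1}(c)$ and is Runge on both sets $X_r(T_k)\cup X_{r+1}(c)$. Let $\psi$ compress $\gamma$ into a very small neighborhood of $c$. Then $\iota$ maps $X_r(T_k\cup\gamma)$ onto an $\cO$-convex set in an arbitrarily small neighborhood of $X_r(T_k)\cup X_{r+1}(c)$. So $f\circ\iota$ is as required.

(b) By Lemma~\ref{lem:bump}(b), $g_0\sim g_1$ on $X_r(T)\cup X_{r+1}(c)$. With $\iota$ as before, we get $g_0\sim g_0\circ\iota\sim g_1\circ\iota\sim g_1$ on $X_r(T\cup\gamma)$.
\end{proof}

Near the critical point over $c_j$, choose coordinates with $h=c_j+\sum z_k^2$. For small $s>0$ put $D_j(s)=\{y=0,\ |x|^2\le s\}$. Let $T(s)$ be the tree formed by the right side of $R$ and the horizontal segments that join it to the points $c_j+s$. For small $a>0$ put
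\[
D=\bigcup D_j(2a),\qquad D'=\bigcup D_j(a),\qquad I=\bigcup\,[c_j,c_j+a].
\]

\begin{lemma}\label{lem:noncrit}
\begin{enumerate}
\item[(a)] $X_2(T(a))$ is a noncritical extension of $X_2(T(2a))\cup\overline{D\setminus D'}$.
\item[(b)] $X_2(I)$ is a noncritical extension of $D'\cup\bigcup X_2(c_j+a)$.
\item[(c)] Let $\Omega$ be a disjoint union of closed horizontal strips of $R$. Let $T\subset\Omega$ consist, in each strip, of the two horizontal sides, a smooth graph over the imaginary axis joining them through the interior, and possibly an interior horizontal segment attached to this graph. If $\Omega\setminus T$ contains no critical value, then $X_0(\Omega)$ is a noncritical extension of $X_0(T)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In each case we use neighborhoods $X_{r+\varepsilon}(\Omega')$, where $\Omega'$ is a thin, smoothly rounded neighborhood of the base. The two boundary faces of such a set meet transversally. It is therefore enough to find vectors $\xi$ with $\xi\tau>0$ that do not point strictly inward; a small change makes them point outward.

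(a), (b) We work over the segment at $c_j$, and translate so that $c_j=0$. There is a smooth psh function $\sigma\ge0$ that equals $|y|^2$ near the critical point and vanishes only on points of the chart with $y=0$. To construct it, cut off $|y|^2$ and add a large multiple of a psh function that vanishes near the critical point and is positive and strictly psh outside a small ball. For small $a$, we have $\sigma=|y|^2$ near $D_j(3a)$, and this disc is the zero set of $\sigma$ over $[0,3a]$. Let $s=2a$ in (a) and $s=a$ in (b), and put
\[
\tau=\sigma\,e^{-N(\Re h-s+\eta)}-\eta ,
\]
with $\eta$ small and then $N$ large. Then $\tau<-\eta/2$ on the disc and where $\Re h\ge s$. If $\tau\le0$, then $\sigma\le\eta$ or $\Re h\ge s-\eta$. So $\{\tau\le0\}$ is as small as required.

Near the disc take $\xi=\sum y_k\,\partial/\partial y_k$. It satisfies
\[
\xi\sigma=2\sigma,\qquad \xi\Re h=-2\sigma,\qquad \xi\Im h=\Im h .
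\]
Away from the disc take a fixed field $\xi$ with $\xi h=-1$, and with $\xi\rho>0$ on $\{\rho=2\}$. For large $N$, both fields satisfy $\xi\tau>0$ on $\{\tau\ge0\}$, and neither points inward.

The function $\tau$ is psh on the fibers. After adding $\varepsilon\rho+M(\Im h)^2$, with $\varepsilon$ small and then $M$ large, it is strictly psh near the part of $X_2$ over the segment. The other properties persist. Finally, compose $\tau$ with a convex nondecreasing function that is constant below $-\eta/3$ and equals the identity near $[0,\infty)$. In case (a), it then extends as a constant over the rest of $T(a)$.

(c) Each component of $\Omega\setminus T$ is a disc attached to $T$ along all of its boundary except one vertical side. Hence there is a smooth function $\psi$ near $\Omega$, negative on $T$, such that $\Omega\cap\{\psi\le0\}$ is a thin neighborhood of $T$ and $\psi$ increases on $\{\psi\ge0\}$ along a vector field that points outward at the vertical sides. For large $N$, the function $e^{N\psi}$ is subharmonic near $\{\psi\ge0\}$. Take $\tau=e^{N\psi\circ h}-1$, cut off just below $0$ as above. Lift the vector field so that $\xi\rho>0$ on $\{\rho=0\}$.
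\end{proof}

\section{The construction of the embedding}

We first embed the part of $X$ over a tree that contains all the critical values. This is the only place where the smooth embedding $\phi$ is used.

\begin{proposition}\label{prop:tree}
For small $a>0$ there is an embedding $f$ of $X_2(T(a)\cup I)$ that is Runge on $X_2(T(a))$ and on $X_2(I)$, is smoothly isotopic to $\phi$, and satisfies $df\simeq\theta$.
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:tree}]
By Proposition~\ref{prop:hyp}, the set $\bigcup X_2(c_j)$ has a Runge embedding $g'$ with $dg'\simeq\theta$. Choose $a$ so small that $g'$ has these properties on $X_2(I)$. By Proposition~\ref{prop:hyp} and Lemma~\ref{lem:arc}(a), the set $X_2(T(a))$ has a Runge embedding $g$ with $dg\simeq\theta$. Put $P=X_2(T(2a))$.

The set $P$ has a small compact neighborhood $N$ that is diffeomorphic to the product of a disc with a Stein domain of dimension $n-1$. So $N$ shrinks by an isotopy into any neighborhood of a complex of real dimension at most $n-1$. After a homotopy we may assume that $\theta=dg$ on $N$. By the Smale--Hirsch theorem, the given homotopy from $d\phi$ to $\theta$ is realized on $N$, up to deformation with fixed ends, by a regular homotopy from $\phi$ to $g$. Since $2(n-1)+1<2n$, this regular homotopy is generically injective near the complex. Shrinking $N$ deforms it to an isotopy. By isotopy extension, we may therefore assume that $\phi=g$ on $N$, and that the homotopy from $d\phi$ to $\theta$ is constant there.

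By (T7), a $C^0$-small isotopy, fixed near $P$, makes $\phi|_D$ totally real in the formal class of $\theta$. We can also arrange that $d\phi$ is complex linear along $D$. By (T6) and Lemma~\ref{lem:disc}, we obtain an embedding $f$ of $P\cup D$, close to $g$ near $P$, that is Runge on $D'$ and on
\[
Z=P\cup\overline{D\setminus D'}.
\]
It is isotopic to $\phi$, and $df\simeq\theta$.

We claim that $f\sim g$ on $Z$. Push the collar $\overline{D\setminus D'}$ radially within itself into the neighborhood of $P$ on which $f$ is close to $g$, keeping a smaller neighborhood of $P$ fixed. By (T6), this isotopy is approximated by injective holomorphic maps $\iota_s$ near $Z$, with $\iota_0=\id$ and $\iota_s(Z)$ $\cO$-convex. Then $f\sim f\circ\iota_1\sim g\circ\iota_1\sim g$ on $Z$.

Apply Proposition~\ref{prop:glue} and Lemma~\ref{lem:noncrit}(a), with $A=D'$ and $B=X_2(T(a))$. We may now assume that $f$ embeds $X_2(T(a))\cup D'$ and is Runge on both parts. By Lemma~\ref{lem:gen}, we may also assume that it is Runge on
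\[
Z'=D'\cup\bigcup X_2(c_j+a).
\]
Proposition~\ref{prop:hyp} gives $f\sim g'$ on $Z'$. Apply Proposition~\ref{prop:glue} once more, with $A=X_2(T(a))$ and $B=X_2(I)$, using Lemma~\ref{lem:noncrit}(b). This gives the required embedding.

In both extensions, the larger set can be pushed by a smooth isotopy into any neighborhood of the smaller one. So the isotopy class of $f$ and the homotopy class of $df$ are unchanged.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $f$ be given by Proposition~\ref{prop:tree}. Choose a smooth arc $\Gamma$ that crosses the interior of $R$ from bottom to top, is a graph over the imaginary axis, and passes through all the points $c_j+a$. We let it run close to the right side of $R$, with thin spikes along the horizontal segments of $T(a)$. By (T1), $f$ then embeds $X_2(\Gamma\cup I)$ and is Runge on $X_2(\Gamma)$ and on $X_2(I)$.

\emph{Step 1: the slabs.} Every horizontal segment $\ell$ across $R$ contains at most one critical value. Start from the fiber over that value, or from any fiber if there is none. Proposition~\ref{prop:hyp} and Lemma~\ref{lem:arc}(a) give a Runge embedding of $X_1(\ell)$ with differential homotopic to $\theta$. By (T1) and compactness, there is a uniform width below which $X_1(S)$ has such an embedding for every horizontal strip $S\subset R$.

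Divide $R$ into closed strips below this width, each meeting $\Gamma$ in an arc much shorter than the number $\delta$ of Lemma~\ref{lem:slide}. Arrange that the segments of $I$ lie in the interiors of distinct even-numbered strips. Let $R_1$ and $R_2$ be the unions of the odd and of the even strips. Translating the images of the individual slabs far apart along a line, we obtain Runge embeddings $g_k$ of $X_1(R_k)$ with $dg_k\simeq\theta$.

\emph{Step 2: the walls.} Mark one interior point of $\Gamma$ in each even strip, choosing $c_j+a$ if the strip contains $c_j$. Let $M$ be the set of marked points. By Lemma~\ref{lem:gen}, we may assume that $f$ is Runge on $X_2(I\cup M)$. Apply Lemma~\ref{lem:slide} to a map $\psi$ that is the identity near $I\cup M$ and compresses each arc of $\Gamma\cap R_2$ into a very small neighborhood of its marked point. Then $f\circ\iota$ embeds $X_1(\Gamma\cup I)$, and by (T1) it is Runge on both
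\[
X_1(\Gamma\cap R_1)\qquad\text{and}\qquad X_1\big((\Gamma\cap R_2)\cup I\big).
\]

Let $T$ be the tree formed by $\Gamma$, $I$ and the horizontal sides of all the strips. Put $T_k=T\cap R_k$. Attach the two halves of each horizontal side by Lemma~\ref{lem:arc}(a). For the top and bottom sides of $R$, first use Lemma~\ref{lem:gen} to add the fiber over the end point of $\Gamma$ to both Runge sets. We obtain an embedding of $X_1(T)$, again denoted by $f$, that is Runge on $X_1(T_1)$ and on $X_1(T_2)$ and satisfies $df\simeq\theta$.

\emph{Step 3: the gluing.} In each component of $T_k$ choose one point, namely the critical value if there is one. By Proposition~\ref{prop:hyp}, $f\sim g_k$ on the union of the fibers $X_0(c)$ over these points. The forest $T_k$ is obtained from these points by attaching arcs. So Lemma~\ref{lem:arc}(b) gives
\[
f\sim g_k\quad\text{on }X_0(T_k),\qquad k=1,2.
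\]
By Lemma~\ref{lem:noncrit}(c), Proposition~\ref{prop:glue} applies with $A=X_0(T_2)$, $B=X_0(R_1)$ and $Z=X_0(T_1)$. It yields an embedding of $X_0(R_1\cup T_2)$ that is Runge on $X_0(R_1)$. This embedding is close to $f$ near $X_0(T_2)$, so it is still related to $g_2$ by $\sim$ there. A last application of Proposition~\ref{prop:glue}, with $A=X_0(R_1)$, $B=X_0(R_2)$ and $Z=X_0(T_2)$, yields an embedding of $X_0(R)\supset K$.

Each operation in Steps 2 and 3 perturbs the embedding, composes it with a map isotopic to the identity, or extends it to a set that can be pushed by a smooth isotopy into any neighborhood of the previous one. Therefore the final embedding is smoothly isotopic to $\phi$ near $K$.
\end{proof}

\end{document}
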